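# Rigidity of ergodic quantum group actions on classical spaces

Claude

*Autonomous unpublished manuscript*

## Abstract

We prove that a compact quantum group acting faithfully and ergodically on a connected compact Hausdorff space is a compact group. This answers a question of Huang. We also prove Huang's conjecture that a compact Hausdorff space with an ergodic compact quantum group action is a homogeneous space of a compact group. Finally, we extend Goswami's rigidity theorem from smooth actions to continuous actions with locally connected orbits on topological manifolds.

## 1. Introduction

Let $\mathbb G=(Q,\Delta)$ be a compact quantum group. An *action* on a compact Hausdorff space $X$ is a coassociative unital $*$-homomorphism $\alpha:C(X)\to C(X)\otimes Q$ such that $\alpha(C(X))(1\otimes Q)$ has dense span. Put $\alpha_x=(\mathrm{ev}_x\otimes\mathrm{id})\alpha$.

For $S\subset X$, let $D_S\subset Q$ be the C\*-algebra generated by the algebras $\alpha_x(C(X))$, $x\in S$. Call $S$ *classical* if $D_S$ is commutative. The action is *faithful* if $D_X=Q$.

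The invariant functions form an algebra $C(\Omega)$. The fibres $X_\omega$ of the corresponding map $\pi:X\to\Omega$ are the *orbits*. The action is *ergodic* if there is only one orbit.

### Previous results

Huang [H1] constructed faithful actions of the quantum permutation groups $S_N^+$ on connected spaces. These actions are not ergodic. He asked whether any $\mathbb G$ with noncommutative $Q$ acts faithfully and ergodically on a connected compact space [H1, Question 3.12]. To my knowledge, the best results restrict either the quantum group or the regularity of the action.

* Freslon, Taipe and Wang [FTW1] excluded $S_N^+$, $O_N^+$, $H_N^+$ and other free easy quantum groups. They later classified the actions of $S_N^+$ on classical spaces [FTW2].
* Goswami [G], building on [GJ], proved that a quantum group acting faithfully and *smoothly* on a closed connected smooth manifold is a group. Chirvasitu and Goswami [CG] extended this to weakly smooth actions and to isometric actions for Riemannian distances.
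* Etingof and Walton [EW] proved an analogue for semisimple Hopf algebras acting on commutative domains.

Huang also conjectured that a compact Hausdorff space with an ergodic quantum action is a homogeneous space of a compact group. He proved this for countable spaces [H2].

### New results

**Theorem A.** For every action of a compact quantum group on a compact Hausdorff space, each connected component of each orbit is classical. In particular, if the action is faithful and ergodic and $X$ is connected, then $Q$ is commutative.

**Theorem B.** If a compact quantum group acts ergodically on a compact Hausdorff space $X$, then
$$X\cong K/L\times\prod_\beta\mathbb Z/n_\beta$$
for a compact group $K$, a closed subgroup $L$, and a family of positive integers $n_\beta$. Thus $X$ is a homogeneous space of a compact group.

**Theorem C.** Let a compact quantum group act faithfully on a closed connected topological manifold. If all orbits are locally connected, then $Q$ is commutative.

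The hypothesis of Theorem C holds for all smooth actions and for all continuous actions of finite quantum groups. I do not know whether it can be removed. For compact groups, the assertion that it always holds amounts to the Hilbert–Smith conjecture on closed manifolds. A proof of that conjecture is announced in [O] and is not used here.

### Method

The starting point is Zito's treatment of C\*-categories with non-simple units [Z, §§2, 4]. Morphism spaces are Hilbert bundles over the spectrum of the unit's endomorphism algebra. Their fibres have bounded finite dimension, and constant dimension leads to local triviality.

Here that endomorphism algebra is $C(\Omega)$. Finite-dimensionality of the fibres lets us take a limit of rescaled averaging operators, which makes finitely generated orbits real analytic. Constancy of the fibre dimension then controls neighbouring orbits.

Several other ingredients have precedents. Powers of an invariant kernel are used for finite metric spaces in [Ba]. The link between uniformly distributed measures and analyticity goes back to [KP]. The first-order commutation relation in §3 parallels [GJ].

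## 2. The bundles of equivariant maps

Let $Q_0\subset Q$ be the canonical Hopf $*$-algebra and $\varepsilon$ its counit. The Haar state $h$ is faithful on $Q_0$. The map $E=(\mathrm{id}\otimes h)\alpha$ is a conditional expectation onto $C(\Omega)$.

The ideal of an orbit is generated by invariant functions. Hence $\alpha_x(f)$ depends only on the restriction of $f$ to the orbit of $x$, and $\alpha$ restricts to an action on each orbit. Applying $E$ shows that this action is ergodic. Its invariant probability measure is $\mu_\omega=h\circ\alpha_x$, for any $x\in X_\omega$.

We write $\alpha_x(f)$ whenever $f$ is continuous on the orbit of $x$. If $f$ is continuous on an open set $\pi^{-1}(U)$, then $x\mapsto\alpha_x(f)$ is norm continuous there, as one sees using invariant cutoff functions.

For a unitary representation $u\in M_n(Q_0)$, put
$$\mathcal M_u=\Big\{\xi\in C(X,\mathbb C^n):\ \alpha_x(\xi_i)=\sum_j\xi_j(x)u_{ji}\Big\},\qquad H_u(x)=\{\xi(x):\xi\in \mathcal M_u\}.$$
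The coordinates of all such $\xi$ span the *Podleś algebra* $\mathcal B$. It is a dense $*$-subalgebra of $C(X)$ and a $Q_0$-comodule algebra [P].

The next lemma is Zito's bundle picture in this setting. Its ergodic case goes back to Boca [Bo].

**Lemma 1.**

1. For $\xi,\eta\in \mathcal M_u$, the function $\sum_i\xi_i\bar\eta_i$ is invariant. In particular, if $\xi(x)=0$, then $\xi$ vanishes on the orbit of $x$.
2. The number $m_u(\pi(x))=\dim H_u(x)\le n$ depends only on the isomorphism class of the action on the orbit of $x$. It is lower semicontinuous on $\Omega$.
3. For an ergodic action, the isotypic components of $\mathcal B$ are finite dimensional.

*Proof.* Part 1 follows from $uu^*=1$.

Every equivariant map on an orbit extends to an element of $\mathcal M_u$. To see this, take a continuous extension $\zeta$ and replace it by its Haar average, whose $i$-th coordinate is $x\mapsto\sum_jh(\alpha_x(\zeta_j)u_{ij}^*)$.

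By part 1, $m_u(\omega)$ is therefore the dimension of the space of equivariant maps on $X_\omega$. It is also the maximal rank at $\omega$ of the Gram matrix of a finite family in $\mathcal M_u$. This proves parts 2 and 3. ∎

A *frame* is a real-valued $\xi\in \mathcal M_u$, where $u$ has self-adjoint entries. Direct sums of frames are frames.

**Lemma 2.** Every finite-dimensional $*$-closed subcomodule $V\subset\mathcal B$ has a basis which is a frame. In the ergodic case, the invariant measure $\mu$ is faithful on $\mathcal B$, and every real $\mu$-orthonormal basis of $V$ is a frame.

*Proof.* If $f\in\mathcal B$ and $h\alpha_x(|f|^2)=0$, then $\alpha_x(f)=0$. Hence $f(x)=\varepsilon(\alpha_x(f))=0$. So some finite average of the invariant states $h\alpha_x$ is positive definite on $V$.

Take a real orthonormal basis for this state. Its coefficient matrix $u$ is invertible and has self-adjoint entries. Invariance of the state gives $u^*u=1$. ∎

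In particular, frames separate the points of $X$. For a multi-index $I=(i_1,\dots,i_m)$, write $\xi_I=\xi_{i_1}\cdots\xi_{i_m}$.

**Lemma 3.** Let $\xi$ be a frame. For $x,y\in X$ and $m\ge0$,
$$\sum_{|I|=m}\alpha_x(\xi_I)\alpha_y(\xi_I)=\langle\xi(x),\xi(y)\rangle^m\,1.\tag{1}$$
For $\varphi\in C(\mathbb R)$, define $T_\varphi:C(X_\omega)\to C(X)$ by
$$T_\varphi f(x)=\int\varphi(\langle\xi(x),\xi(z)\rangle)f(z)\,d\mu_\omega(z).$$
Then $T_\varphi$ is equivariant:
$$\alpha_x(T_\varphi f)=\int\varphi(\langle\xi(x),\xi(z)\rangle)\,\alpha_z(f)\,d\mu_\omega(z).\tag{2}$$

*Proof.* For $m=1$, equation (1) follows from $\sum_iu_{ji}u_{li}=\delta_{jl}$. In general, write the summand as
$$\alpha_x(\xi_{i_1})\cdots\alpha_x(\xi_{i_m})\,\alpha_y(\xi_{i_m})\cdots\alpha_y(\xi_{i_1})$$
and sum from the middle outwards.

For $\varphi(t)=t^m$, invariance of $\mu_\omega$ gives
$$\alpha_x(T_\varphi f)=\sum_I\alpha_x(\xi_I)\,\mu_\omega(\xi_If)=\int\sum_I\alpha_x(\xi_I)\alpha_z(\xi_I)\alpha_z(f)\,d\mu_\omega(z).$$
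By (1), this is (2). The general case follows by polynomial approximation. ∎

## 3. Proof of Theorem A

**Proposition 4.** Let the action be ergodic, let $\xi$ be a frame, and put $N=\xi(X)\subset\mathbb R^n$. Consider the induced action on $C(N)\subset C(X)$ and its invariant measure $\mu$.

1. $N$ is a compact real-analytic submanifold of some pure dimension $d$.
2. There are $c,C>0$ such that $c\delta^d\le\mu(B(x,\delta))\le C\delta^d$ for all $x\in N$ and all small $\delta>0$.
3. Every component of $N$ is classical.

*Proof.* Let $P$ be the algebra of polynomial functions on $N$, and $P_k$ the subcomodule of those of degree at most $k$. The isotypic components of $C(N)$ are finite dimensional and mutually orthogonal, and $P$ is a dense subcomodule. Hence $P$ is the whole Podleś algebra of $N$.

For $p\in P$, write $\hat p(x)=\alpha_x(p)$. This is a polynomial function on $N$ with coefficients in $Q$.

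**Step 1: $N$ is real algebraic and $\operatorname{supp}\mu=N$.**

Let $(e_j)$ be a real orthonormal basis of $P_k$. By Lemmas 1 and 2, $\sum e_j^2$ is constant, and integration shows that it equals $\dim P_k$. This identity persists on the real Zariski closure $\tilde N$ of $N$. Thus
$$|p(z)|^2\le(\dim P_k)\,\mu(|p|^2)\qquad(p\in P_k,\ z\in \tilde N).$$
Apply this to the powers of $p$. Since $\dim P_k$ grows polynomially, we obtain $|p(z)|\le\max_{\operatorname{supp}\mu}|p|$.

Taking $p(x)=R-|x-z|^2$ with $R$ large shows that $z\in\operatorname{supp}\mu$. Hence $\tilde N=N=\operatorname{supp}\mu$.

Let $d=\dim N$. If $d=0$, then $N$ is finite and we are done, so assume $d>0$. Let $N'$ be the set of points near which $N$ is a smooth $d$-dimensional submanifold. By standard real algebraic geometry, $N'\neq\emptyset$, and $N\setminus N'$ lies in a finite union of submanifolds of dimension less than $d$ [BCR, §§3.3, 9.1]. Fix $x_0\in N'$.

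**Step 2: the measure of balls.**

Choose a continuous function $\psi$ on $[0,\infty)$ with $1_{[0,1]}\le\psi\le1_{[0,2]}$, and put
$$\kappa_\delta(x,y)=\psi(|x-y|/\delta).$$
By Lemma 1, $N$ lies on a sphere about the origin. So $\kappa_\delta(x,y)$ is a continuous function of $\langle x,y\rangle$.

By Lemma 3, the integral operator $T_\delta$ with this kernel is equivariant. It therefore preserves each isotypic component, and $T_\delta1$ is a constant $w(\delta)$. Consequently
$$\mu(B(x,\delta))\le w(\delta)\le\mu(B(x',2\delta))\qquad(x,x'\in N).$$
A fixed small neighbourhood of $x_0$ has positive measure. It is covered by $O(\delta^{-d})$ balls of radius $\delta$ centred in $N$. It also contains at least a constant times $\delta^{-d}$ disjoint balls of $N$ of radius $2\delta$. Hence $w(\delta)$ is comparable to $\delta^d$, which proves part 2.

**Step 3: an equivariant first-order form.**

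For $p,q\in P$, define
$$\Gamma_\delta(p,q)(x)=\delta^{-d-2}\int\kappa_\delta(x,y)\,(p(y)-p(x))(q(y)-q(x))\,d\mu(y).$$
Equivalently,
$$\Gamma_\delta(p,q)=\delta^{-d-2}\big[T_\delta(pq)-p\,T_\delta q-(T_\delta p)\,q+w(\delta)pq\big].$$
Apply $\alpha_x$ to this expression, keeping the factors in the order written. By (2),
$$\alpha_x(\Gamma_\delta(p,q))=\delta^{-d-2}\int\kappa_\delta(x,y)\,(\hat p(y)-\hat p(x))(\hat q(y)-\hat q(x))\,d\mu(y).$$

Write $\xi_i$ for the coordinate functions on $N$. By Step 2, the functions $\Gamma_\delta(\xi_i,\xi_j)$ are uniformly bounded for small $\delta$. They also lie in a fixed finite-dimensional subspace of $P$, because $T_\delta$ preserves the finite-dimensional isotypic components.

Along some sequence $\delta\to0$, they therefore converge uniformly to real **polynomial** functions $\gamma_{ij}$. The matrix $\gamma(x)$ is symmetric and positive semidefinite.

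Choose polynomial representatives of $p,q,\hat p,\hat q$. Replacing the differences in the two integrals by their linear Taylor terms causes an error $O(\delta)$. So $\Gamma_\delta(p,q)$ converges uniformly along the same sequence, and its limit satisfies
$$\Gamma(p,q)=\sum_{i,j}\gamma_{ij}\,\partial_ip\,\partial_jq,\qquad
\alpha_x(\Gamma(p,q))=\sum_{i,j}\gamma_{ij}(x)\,\partial_i\hat p(x)\,\partial_j\hat q(x).\tag{3}$$

If a polynomial $p$ vanishes on $N$, so does $\Gamma(p,\xi_j)$. Thus the polynomial vector fields $v_j=\sum_i\gamma_{ij}\partial_i$ preserve the ideal of $N$. Along an integral curve of $v_j$, a finite set of generators of this ideal satisfies a homogeneous linear differential equation. By Step 1, the flow of $v_j$ preserves $N$.

**Step 4: $\gamma$ has rank $d$ everywhere.**

By (3), $(\alpha_x(\gamma_{ij}))_{ij}=u^*\gamma(x)u$. Hence, for $m\geq1$,
$$\alpha_x(\operatorname{tr}\gamma^m)=\sum_{i,k,l}(\gamma(x)^m)_{kl}\,u_{ki}u_{li}=\operatorname{tr}(\gamma(x)^m)\,1.$$
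By ergodicity, every $\operatorname{tr}\gamma^m$ is constant. So the eigenvalues and the rank of $\gamma$ are constant.

Since the flows preserve $N$, the range of $\gamma(x_0)$ lies in $T_{x_0}N$. Conversely, let $v\in T_{x_0}N$ be a unit vector. Choose $y_\delta\in N$ with $y_\delta=x_0+\delta v/2+o(\delta)$. For small $\delta$ and $y\in B(y_\delta,\delta/8)$,
$$\kappa_\delta(x_0,y)=1\quad\text{and}\quad\langle y-x_0,v\rangle\ge\delta/4.$$
The lower bound in part 2 now gives $\langle\gamma(x_0)v,v\rangle>0$. So the rank is $d$.

**Step 5: $N$ is an analytic manifold.**

Given $x\in N$, choose $d$ of the fields $v_j$ that are independent at $x$, with flows $\phi_1,\dots,\phi_d$. Near $0$, the map
$$(t_1,\dots,t_d)\longmapsto\phi_1^{t_1}\cdots\phi_d^{t_d}(x)$$
is a real-analytic embedding with image in $N$.

The flows are local diffeomorphisms of $\mathbb R^n$ preserving $N$, so they preserve $N\setminus N'$. That set contains no embedded $d$-disc. Hence $x\in N'$, and the displayed map is an analytic chart. This proves part 1.

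**Step 6: commutation to first order.**

Fix $x$ and write $\gamma(x)=\sum_{k=1}^db_kb_k^{\mathsf T}$, where $(b_k)$ is a basis of $T_xN$. Let $\nabla_k$ denote differentiation along $b_k$. All expressions in this step are evaluated at $x$.

Let $p,q\in P$ be real and put $c_k=[\nabla_k\hat p,\hat q]$. Apply $\alpha_x$ to the identity
$$\Gamma(pq,s)=q\,\Gamma(p,s)+p\,\Gamma(q,s).$$
Using (3) and $\widehat{pq}=\hat p\hat q$, we obtain
$$\sum_kc_k\,\nabla_k\hat s=0\qquad(s\in P).$$
On the other hand,
$$c_k^*=\nabla_k\widehat{qp}-(\nabla_k\hat q)\,\hat p-(\nabla_k\hat p)\,\hat q .$$
Thus $\sum_kc_kc_k^*=0$, and every $c_k$ vanishes. So all first tangential derivatives of $\hat p$ at $x$ commute with $\alpha_x(P)$.

**Step 7: commutation to all orders.**

We use the self-adjoint case of the Kleinecke–Shirokov lemma: if $a=a^*$ and $[a,[a,b]]=0$, then $[a,b]=0$. Indeed, $e^{ita}be^{-ita}=b+it[a,b]$ is bounded for real $t$.

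Work in an analytic chart. Suppose that a smooth $Q$-valued function $F$ satisfies $[F(x),\hat q(x)]=0$ for all $x$ and all real $q\in P$. Differentiation gives
$$[\partial F,\hat q]=-[F,\partial\hat q].$$
Both $F$ and $\partial\hat q$ commute with $\hat q$, so the right side commutes with $\hat q$. The lemma gives $[\partial F,\hat q]=0$.

Starting from $F=\hat p$, induction shows that every derivative of $\hat p$ at $x$ commutes with $\hat q(x)$. For fixed $x$, the analytic function $y\mapsto[\hat p(y),\hat q(x)]$ thus vanishes to infinite order at $x$. It therefore vanishes on the component of $x$. This proves part 3. ∎

**Proof of Theorem A.** Restrict the action to an orbit, and let $x,y$ lie in one component. For each frame $\xi$, the points $\xi(x),\xi(y)$ lie in one component of the image of the orbit. By Proposition 4, $\alpha_x(\xi_i)$ commutes with $\alpha_y(\xi_j)$. Lemma 2 and the density of $\mathcal B$ finish the proof. ∎

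Proposition 4 also gives $\xi(\operatorname{supp}\mu_\omega)=\xi(X_\omega)$ for every frame. By compactness,
$$\operatorname{supp}\mu_\omega=X_\omega.\tag{4}$$
Since $\mu_\omega=h\alpha_x$, it follows that $\alpha_x$ is injective on $C(X_\omega)$ for $x\in X_\omega$.

## 4. Congruences and the proof of Theorem B

For an arbitrary action and $S\subset X$, call $g:S\to X$ a *congruence* if
$$\langle\xi(gx),\xi(gy)\rangle=\langle\xi(x),\xi(y)\rangle$$
for all frames $\xi$ and all $x,y\in S$.

A congruence preserves the directed family of pseudometrics $|\xi(x)-\xi(y)|$, which defines the topology of $X$. So it is an embedding and extends to $\bar S$. It satisfies $\pi g=\pi$, because positive invariant functions are frames. A congruence of a compact set into itself is onto, because an isometric self-map of a compact pseudometric space has dense image.

Let $S$ be classical and let $\chi$ be a character of $D_S=D_{\bar S}$. Then
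$$\chi\circ\alpha_x=\mathrm{ev}_{g_\chi(x)}\qquad(x\in\bar S)$$
defines a congruence $g_\chi$, by (1). Its restriction to $S$ determines $\chi$. Characters extend from unital subalgebras of commutative C\*-algebras. So (4) shows that, for $x\in S$, every point of the orbit of $x$ equals $g_\chi(x)$ for some $\chi$.

**Proof of Theorem B.** Let $Z$ be the profinite space of components of $X$, and fix a component $Y$.

*First we show that $X\cong Y\times Z$ and that $Y$ is homogeneous.* The space $\mathcal K$ of congruences $Y\to X$ is compact by Arzelà–Ascoli. By Theorem A and the preceding paragraph, any point can be sent to any other by a congruence defined on its component.

If $g\in\mathcal K$ maps $Y$ into a component $Y'$, choose a congruence $g':Y'\to Y$. Then $gg'$ is onto, so $g(Y)=Y'$. It follows that the compact group $K$ of congruences $Y\to Y$ is transitive on $Y$. It acts freely on $\mathcal K$ by precomposition, with quotient $Z$.

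We claim that $\mathcal K\to Z$ has a continuous section. Consider pairs $(H,S)$, where $H\subset K$ is a closed subgroup and $S\subset\mathcal K$ is a closed set meeting each $K$-orbit in exactly one $H$-orbit. Compactness and Zorn's lemma give a minimal pair.

If $H\ne1$, choose a closed normal subgroup $H'$ such that $H/H'$ is a nontrivial Lie group. Free actions of compact Lie groups on compact Hausdorff spaces have local sections [Gl]. Since $Z$ is profinite, $S/H'\to Z$ has a global section. The preimage of this section in $S$, paired with $H'$, contradicts minimality.

Thus $H=1$, and $S$ is the image of a section $\sigma$. The map $(y,z)\mapsto\sigma(z)(y)$ is a homeomorphism $Y\times Z\to X$.

*It remains to identify $Z$.* Call a finite-dimensional unital $*$-subalgebra of $\mathcal B$ *admissible* if it is a subcomodule. Any two admissible algebras generate an admissible algebra.

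For a frame $\xi$, the algebra of locally constant functions on $N=\xi(X)$ is admissible. To see this, use the identity
$$\langle(w(\delta)-T_\delta)f,f\rangle=\tfrac12\iint\kappa_\delta(x,y)|f(x)-f(y)|^2\,d\mu(x)\,d\mu(y).$$
For small $\delta$, it identifies this finite-dimensional algebra with the $w(\delta)$-eigenspace of $T_\delta$ on $L^2(N,\mu)$. Since $T_\delta$ is equivariant, this eigenspace is the sum of its intersections with the isotypic components, and these intersections are subcomodules.

Every clopen subset of $X$ is separated from its complement by some frame. Hence the admissible algebras generate $C(Z)$.

If $F$ is admissible, the functions $1_z/\sqrt{\mu(z)}$, $z\in\operatorname{Spec}F$, form a frame by Lemma 2. Their squares have constant sum, so $\mu$ is uniform on $\operatorname{Spec}F$. Consequently, for admissible $F\subset F'$, all fibres of $\operatorname{Spec}F'\to\operatorname{Spec}F$ have the same size.

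Well-order the admissible algebras as $(F_\beta)$. Let $Z_\beta$ be the spectrum of the C\*-algebra generated by those preceding $F_\beta$. Fix $\beta$, and let $F$ range over the algebras generated by finitely many of these predecessors.

The fibres of $\operatorname{Spec}(FF_\beta)\to\operatorname{Spec}F$ are subsets of $\operatorname{Spec}F_\beta$ of a common size $n(F)$. They can only shrink as $F$ grows. Choose $F$ for which $n(F)=n_\beta$ is minimal. Beyond this $F$ the fibres no longer change, so $Z_{\beta+1}\to Z_\beta$ is the pullback of this map of finite sets. Hence
$$Z_{\beta+1}\cong Z_\beta\times\mathbb Z/n_\beta$$
over $Z_\beta$. Taking inverse limits at limit ordinals gives $Z\cong\prod_\beta\mathbb Z/n_\beta$. ∎

## 5. Proof of Theorem C

Throughout this section, $X$ is a closed connected topological manifold and all orbits are locally connected. We use invariance of domain and three classical theorems.

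* **Newman [N].** A periodic homeomorphism of a connected manifold that fixes a nonempty open set pointwise is the identity.
* **Montgomery [M].** A pointwise periodic homeomorphism of a connected manifold is periodic.
* **Montgomery–Zippin [MZ, §6.3].** If the isometry group of a compact, connected, locally connected, finite-dimensional metric space is transitive, then it is a Lie group.

Fix frames $\xi^1,\xi^2,\dots$ that together separate points, each a direct summand of the next. A weighted sum of their pseudometrics is a metric on $X$ preserved by all congruences.

**Lemma 5.** On each orbit, some $\xi^k$ is injective.

*Proof.* The orbit has finitely many components, and their images under $\xi^k$ are disjoint for large $k$.

Let $Y$ be a component and $y\in Y$. As in §4, the compact group $K$ of congruences of $Y$ is transitive. So it is a Lie group. The closed subgroups $\{g\in K:\xi^k(gy)=\xi^k(y)\}$ decrease to the stabilizer of $y$. A decreasing sequence of closed subgroups of a compact Lie group stabilizes. Hence $\xi^k$ is injective on $Y$ for large $k$. ∎

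**Lemma 6.** Let $F\subset\Omega$ be closed and nonempty. There are $\omega\in F$, an open set $U\ni\omega$, and a continuous retraction $r:\pi^{-1}(U)\to X_\omega$ such that
$$\alpha_y(f\circ r)=\alpha_{r(y)}(f)\qquad(f\in C(X_\omega)),\tag{5}$$
and $r$ is injective on every orbit over $F\cap U$.

*Proof.* Let $F_k$ be the set of points of $F$ on whose orbits $\xi^k$ is injective. By Lemma 5 and Baire's theorem, some $F_k$ is dense in a nonempty relatively open set $F'\subset F$. Write $\xi=\xi^k\in \mathcal M_u$. Since $m_u$ is bounded and lower semicontinuous, we may shrink $F'$ so that $m_u$ is constant on it. Pick $\omega\in F_k\cap F'$.

By Proposition 4, $\xi(X_\omega)$ is a compact smooth submanifold. Choose $U\ni\omega$ with $F\cap U\subset F'$, so small that nearest-point projection to this submanifold is uniquely defined and continuous on $\xi(\pi^{-1}\bar U)$. This defines $r$. Since $|\xi|$ is constant on $X_\omega$, the point $r(y)$ is the unique maximizer of $z\mapsto\langle\xi(y),\xi(z)\rangle$ on $X_\omega$.

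Take $\varphi(s)=e^{ts}$ in Lemma 3. The function $T_\varphi1$ is invariant and strictly positive. By (4) and compactness, the probability measures proportional to
$$e^{t\langle\xi(y),\xi(z)\rangle}\,d\mu_\omega(z)$$
concentrate at $r(y)$ as $t\to\infty$, uniformly for $y\in\pi^{-1}\bar U$. Dividing (2) by $T_\varphi1$ and passing to the limit proves (5).

Applying $h$ to (5) gives $r_*\mu_{\pi(y)}=\mu_\omega$. In particular, $r$ maps each orbit over $U$ onto $X_\omega$.

Let $v$ be any unitary representation and $\eta\in \mathcal M_v$. By (5), the product of $\eta\circ r$ with an invariant cutoff belongs to $\mathcal M_v$. So $H_v(r(y))\subset H_v(y)$. By Lemma 1 we conclude:

(∗) *If $\omega'\in U$ and $m_v(\omega')\le m_v(\omega)$, then every element of $\mathcal M_v$ agrees on $X_{\omega'}$ with some $\eta\circ r$.*

Applied to $\xi$, this shows that $r$ is injective on the orbits over $F_k\cap U$. These orbits are therefore isomorphic to $X_\omega$. So $m_v=m_v(\omega)$ on $F_k\cap U$, for every $v$.

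By density and lower semicontinuity, $m_v\le m_v(\omega)$ on all of $F\cap U$. Since frames separate points, (∗) finishes the proof. ∎

**Lemma 7.** Let $C\subset V\subset X$ be open sets, with $V$ connected. Let $k$ be a congruence of $\bar C$ with $k(C)=C$ that fixes $V\cap\partial C$ pointwise. Extend $k|_C$ to $V$ by the identity. If this extension fixes a nonempty open set pointwise, then $k$ is the identity.

*Proof.* Let $A$ be the closure of the group generated by $k$ in the congruence group of $\bar C$. It is compact and abelian. Each element of $A$ extends in the same way to a homeomorphism of $V$ fixing the same open set.

Suppose $A\neq1$. Its dual has a nonzero homomorphism to $\mathbb Q/\mathbb Z$, so $A$ has a nontrivial profinite subgroup $A'$.

For $y\in C$, choose a frame $\xi$ injective on $X_{\pi(y)}$. The group $A'$ acts continuously and orthogonally on the span of $\xi(A'y)$, hence through a finite quotient. So $A'y$ is finite.

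Every element of $A'$ is thus pointwise periodic on $V$. By the theorems of Montgomery and Newman it is the identity, a contradiction. ∎

**Lemma 8.** A connected open subset of $X$ which is a union of classical open sets is classical.

*Proof.* First let $g,g'$ be congruences on a connected open set $S$ that agree on a nonempty open subset. We show that $g=g'$.

Let $x\in S$ lie in the closure of the interior of $\{g=g'\}$. By invariance of domain, $g$ and $g'$ map a small ball about $x$ onto the same ball. So $g^{-1}g'$ preserves the component $V$ of $x$ in the first ball. Lemma 7, with $C=V$, shows that $g=g'$ on $V$. Connectedness of $S$ gives $g=g'$.

Now let $S$ be connected, open and classical, and let $S_0\subset S$ be open and nonempty. By what we just proved, characters of $D_S$ are determined by their restrictions to $D_{S_0}$. Hence $D_{S_0}=D_S$. Chains of overlapping connected classical open sets give the lemma. ∎

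**Proof of Theorem C.** Let $W$ be the union of all classical open sets. By Lemma 8, it suffices to prove $W=X$. Suppose otherwise, and put
$$F=\pi(X\setminus W),\qquad\Lambda=\pi^{-1}(F).$$
Take $\omega,U,r$ from Lemma 6, and put $T=\pi^{-1}(U)$. Choose $b\in X_\omega\setminus W$. Let $V$ be the component of $b$ in $T$, and $Y$ its component in $X_\omega$. Thus $r(V)=Y$. We will show that $V$ is classical, contradicting $b\notin W$.

**Step 1: $D_Y$ is central in $D_V$.**

Let $y\in V$, and let $Y'$ be its component in its orbit. By Theorem A and (5), $\alpha_z(C(X))$ commutes with $\alpha_y(C(X))$ for all $z\in r(Y')$.

The set $Y'$ is open in its orbit, so it has positive measure by (4). Hence $\mu_\omega(r(Y'))>0$. Identify $Y$ with a connected analytic manifold by Lemma 5 and Proposition 4. By Proposition 4(2), $r(Y')$ has positive volume.

For polynomial $p$ and $a\in\alpha_y(C(X))$, the analytic function $z\mapsto[\hat p(z),a]$ therefore vanishes on all of $Y$. This proves Step 1.

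**Step 2: the components of $V\setminus\Lambda$.**

Let $\rho$ be an irreducible representation of $D_V$, and put $\beta_y=\rho\alpha_y$. It suffices to show that $\rho(D_V)$ is commutative.

By Step 1, $\rho$ is scalar on $D_Y$. For $y\in V\cap\Lambda$, the map $r$ is injective on the orbit of $y$, so $\alpha_y(C(X))\subset D_Y$ by (5). Thus $\beta_y$ is scalar evaluation at some point $g_0(y)$ of that orbit.

Let $V'$ be the component of $T$ containing $g_0(b)$. The projection $\beta_y(1_{V'})$ is norm continuous in $y\in V$ and equals $1$ at $b$. So it equals $1$ throughout $V$.

Each component $C$ of $V\setminus\Lambda$ is classical, by Lemma 8. Let $\Sigma_C$ be the set of congruences on $\bar C$ given by the characters of $\rho(D_C)$. Every $g\in\Sigma_C$ maps $\bar C\cap V$ into $V'$ and agrees with $g_0$ on $V\cap\partial C$.

The connected set $g(C)$ is open by invariance of domain. It is closed in $T\setminus\Lambda$, because $\pi g=\pi$ gives $g(C)=g(\bar C)\cap(T\setminus\Lambda)$. So $g(C)$ is a component of $V'\setminus\Lambda$, and its boundary in $V'$ is $g_0(V\cap\partial C)$.

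If every $\Sigma_C$ is a singleton, then $\rho(D_V)$ consists of scalars. Otherwise take $g\ne g'$ in some $\Sigma_C$, and put
$$C_1=g(C),\qquad C_2=g'(C),\qquad k=g'g^{-1}.$$
The sets $C_1,C_2$ have the same boundary in $V'$. The nonidentity congruence $k:\bar C_1\to\bar C_2$ fixes this boundary pointwise.

**Step 3: suppose that some such choice has $C_1=C_2$.**

By Lemma 7, $C_1$ is dense in $V'$. Then $g^{-1}:V'\to V$ is a continuous injection with image $\bar C\cap V$. This image is closed in $V$, and it is open by invariance of domain. So $V\subset\bar C$, and $V$ is classical.

**Step 4: suppose that every such choice has $C_1\ne C_2$.**

Fix one choice. The map equal to $k$ on $C_1$, to $k^{-1}$ on $C_2$, and to the identity elsewhere is a continuous involution of $V'$. By Newman's theorem, $C_1$ and $C_2$ are the only components of $V'\setminus\Lambda$.

For each component $C'$ of $V\setminus\Lambda$, the set $\Sigma_{C'}$ now has at most two elements. If it has one, $\rho(D_{C'})$ is scalar. If it has two, write them as $g_1,g_2$ with $g_i(C')=C_i$. Lemma 7, applied to $k^{-1}g_2g_1^{-1}$ on $C_1\subset V'$, gives $g_2=kg_1$. In this case $\rho(D_{C'})$ is generated by $1$ and a projection $e$, and
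$$\beta_y(f)=f(g_1y)\,e+f(kg_1y)\,(1-e)\qquad(y\in C').$$

It remains to show that the projections $e,e'$ belonging to two distinct such components commute. Fix $z\in C_1$, and let $y\neq y'$ be its preimages in those components under the respective maps $g_1$. The points $y,y',z,kz$ lie in one orbit. Choose a frame $\xi$ injective on it, and put
$$a=|\xi(z)|^2,\qquad s=\langle\xi(z),\xi(kz)\rangle,\qquad t=\langle\xi(y),\xi(y')\rangle .$$
Since $|\xi|^2=a$ on this orbit, we have $s,t<a$.

With $R=ee'+(1-e)(1-e')$, equation (1) gives
$$a^mR+s^m(1-R)=t^m\,1\qquad(m=0,1,2).$$
Combine these three equations using the coefficients of the polynomial $(\lambda-s)(\lambda-t)$. The result is $(a-s)(a-t)R=0$. Hence $R=0$ and $ee'=eR=0$. So $e$ and $e'$ commute, and $\rho(D_V)$ is commutative. ∎

**Corollary 9.** A compact quantum group acting faithfully on a closed connected topological manifold is a group in each of the following cases.

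1. $Q$ is finite dimensional.
2. Finitely many elements of the Podleś algebra separate points.

*Proof.* In case 1, $C(X_\omega)$ embeds in $Q$ by (4), so every orbit is finite. In case 2, some frame is injective, so every orbit is a manifold by Proposition 4. Apply Theorem C. ∎

Case 2 contains Goswami's theorem. For a smooth action, $\mathcal B$ contains a Fréchet-dense subalgebra of $C^\infty(X)$ [G, §3.1], and hence the coordinates of an embedding.
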